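\documentclass[12pt]{article}

\usepackage{latexsym,amssymb,amsmath}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\sma}{\left(\begin{array}}
\newcommand{\fma}{\end{array}\right)}

\newtheorem{lem}{Lemma}[section]
\newtheorem{co}[lem]{Corollary}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newenvironment{proof}{\noindent\textbf{Proof.}}{\hspace*{\fill}$\Box$\medskip}

\begin{document}
\title{Three-manifold groups are virtually linear in dimension seven}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every finitely generated 3-manifold group has a finite index
subgroup which embeds in $GL(7,\C)$. Thus Thurston's question on four
dimensional representations has a positive answer up to finite index, once 4
is replaced by an absolute constant. We also obtain bounds for the groups
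themselves when all JSJ pieces are hyperbolic. Dimension 33 is enough if the
pieces satisfy a condition on rational homology, and in general there is a
bound which depends only on which pieces are used, not on how many copies are
taken or how they are glued.
\end{abstract}

\section{Introduction}

The fundamental group of a compact 3-manifold is now known to be linear. For
geometric manifolds this is classical. For most other manifolds it comes from
virtual specialness, by work of Agol \cite{ag13}, Wise \cite{wbook}, Y.\,Liu
\cite{liu} and Przytycki and Wise \cite{pw}. The remaining closed graph
manifolds were recently dealt with by Wise \cite{wgm} and by Wu and Ye
\cite{wy}.

It is much less clear how large the matrices have to be. Thurston asked in
\cite{kir} Problem 3.33(A) whether every finitely generated 3-manifold group
embeds in $GL(4,\R)$, and Button showed in \cite{but14} that the answer is no,
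over any field. Aschenbrenner, Friedl and Wilton then asked in \cite{afw}
Question 7.3.1(2) whether some other dimension works for all 3-manifolds at
once. Special cube complexes are of little help here. They embed a finite index
subgroup in a right angled Artin group with an uncontrolled number of
generators, and in his study of minimal dimensions \cite{but16} Button
suggests that the resulting representations are far larger than necessary.

There has been recent progress for manifolds with no hyperbolic piece. Wise
\cite{wgm} embeds a finite index subgroup of any closed non geometric graph
manifold group in $GL(5,\Q[u])$. Guo \cite{guo} embeds every Seifert manifold
group in $GL(10,\R)$, and reports that the preprint \cite{hex} states a bound
of 1372 for graph manifolds. However for non geometric manifolds with a
hyperbolic piece we know of no earlier uniform bound, even if one is allowed to
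pass to a finite cover first.

Our main result, Theorem \ref{main}, is that {\it every finitely generated
3-manifold group has a finite index subgroup which embeds in $GL(7,\C)$}, and
hence in $GL(14,\R)$. We do not bound the index, so the question in \cite{afw}
for the groups themselves is not settled in full. We do answer it for a large
class of manifolds. Theorem \ref{nocover} gives a faithful representation of
dimension 33, with no finite cover, for any manifold glued from hyperbolic
pieces in which the boundary tori inject into rational homology with distinct
images. Corollary \ref{finite} gives a uniform bound for all manifolds glued
from copies of any finite set of hyperbolic pieces.

The difficulty with a hyperbolic piece is rigidity. Its 2-dimensional holonomy
representation remembers the shape of each cusp, and the piece on the other
side of that cusp will in general have a different shape. So we make each piece
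imitate its neighbours. We construct an auxiliary 5-dimensional representation
of the piece which, on every boundary torus simultaneously, is the sum of the
neighbour's 2-dimensional representation and a 3-dimensional representation
that carries no information about shapes. The point is that five dimensions
suffice however many cusps there are and whatever shapes are prescribed. After
adding the holonomy, the two sides of every torus agree.

The representations of the pieces are then combined using a parameter whose
degree records the length of a normal form. This idea is not ours: it goes back
to Shalen \cite{sha}, and polynomial parameters are also used by Wise in
\cite{wtub} and \cite{wgm}. The latter is the closest earlier work, and our
treatment of Seifert fibred pieces should be seen as a variation on it. Virtual
specialness is used only for lattices in $PSL(2,\C)$, so we also obtain a new
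proof that mixed 3-manifold groups are linear.

Section 2 describes the representations of tori that we need and gives the
combination result. Section 3, which is the heart of the paper, constructs the
auxiliary representation for hyperbolic pieces, and Section 4 does the same for
Seifert fibred pieces. The main theorem is proved in Section 5, and the results
that need no finite cover are in Section 6.

\section{Preliminaries}

As in \cite{but16}, we write $m_0(G)$ for the least $d$ such that the finitely
generated group $G$ embeds in $GL(d,\C)$. Any other field of characteristic
zero would give nothing smaller, because a finitely generated field of
characteristic zero embeds in $\C$. If $H$ has finite index in $G$ then
inducing gives $m_0(G)\leq [G:H]\,m_0(H)$. All representations will be over
$\C$, and covers are connected unless we say otherwise.

\subsection{Representations of tori}

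We use the same letter $T$ for a torus and for its fundamental group, and we
put $T_\C=H_1(T;\C)$. A {\it direction} on $T$ is a non zero vector
$v\in T_\C$, considered up to scalars. Given $v$, choose a non zero linear map
$\psi:T_\C\rightarrow\C$ with $\psi(v)=0$. Choose also a basis $\alpha,\beta$
of the dual of $T_\C$. We define two representations of $T$ by
\[J_v:t\mapsto\sma{cc}1&\psi(t)\\0&1\fma\qquad\mbox{and}\qquad
Q:t\mapsto\sma{ccc}1&\alpha(t)&\beta(t)\\0&1&0\\0&0&1\fma.\]
Up to isomorphism $J_v$ depends only on the direction $v$. Moreover $Q$ depends
on no choices at all, since changing $\alpha,\beta$ amounts to changing the
last two basis vectors. A finite cover $T'\rightarrow T$ identifies $T'_\C$
with $T_\C$, and then $J_v$ and $Q$ restrict to the representations of $T'$
with the same names.

If $T$ is oriented then its intersection form extends bilinearly to $T_\C$. The
number $i\,(v\cdot\overline v)$ is real, and it is zero exactly when $v$ is a
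multiple of a real vector. Otherwise we say that the direction $v$ is
{\it non real} and we call the sign of this number the {\it sign} of $v$. The
sign is unchanged in finite covers. It is reversed by complex conjugation, and
by reversing the orientation of $T$.

\subsection{Establishing faithfulness}

Our conventions for a finite graph of groups follow \cite{ser}. Each vertex $s$
has a group $G_s$. Each oriented edge $e$ has a reverse $\overline e$, an
origin $o(e)$, a subgroup $T_e\leq G_{o(e)}$ and an isomorphism $g\mapsto g^e$
from $T_e$ to $T_{\overline e}$. The fundamental group consists of the words
\begin{equation}\label{word}
g_0e_1g_1\ldots e_mg_m
\end{equation}
that follow a closed path at a base vertex, subject to the relations
$e\overline e=1$ and $ge=eg^e$ for $g\in T_e$. Any element outside the base
vertex group is given by a word with $m\geq1$ which is {\it reduced}, meaning
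that $g_i\notin T_{\overline e_i}$ whenever $e_{i+1}=\overline e_i$.

\begin{prop}\label{glue}
Take a finite graph of countable groups. Suppose that each $G_s$ has a faithful
representation of determinant one on a $d$-dimensional space
$V_s=U_s\oplus W_s$, preserving both summands. Suppose also that for each
oriented edge $e$ we have the following.\\
(a) There are a vector $x_e\in U_{o(e)}$ and a linear functional $f_e$ on
$U_{o(e)}$, both fixed by $T_e$. If $o(e)=o(e')=s$ and $g\in G_s$ then
$f_e(gx_{e'})=0$ if and only if $e=e'$ and $g\in T_e$.\\
(b) There is an isomorphism $\theta_e:V_{o(\overline e)}\rightarrow V_{o(e)}$
such that $g\theta_e=\theta_eg^e$ for all $g\in T_e$, with
$\theta_{\overline e}=\theta_e^{-1}$ and
$\theta_e(U_{o(\overline e)})\subseteq W_{o(e)}$.\\
Then the fundamental group embeds in $SL(d,\C)$.
\end{prop}
\begin{proof}
Identify each $V_s$ with $\C^d$ and rescale so that each $\theta_e$ has
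determinant one. Extend $f_e$ by zero on $W_{o(e)}$. All of our data is defined
over a countable subfield $k$ of $\C$. Choose complex numbers $u$ and
$a_e,c_e$, with one pair for each oriented edge, that are algebraically
independent over $k$. Put
\[X_e=a_ex_e+a_{\overline e}\,\theta_ex_{\overline e}\qquad\mbox{and}\qquad
F_e=c_ef_e+c_{\overline e}\,f_{\overline e}\,\theta_e^{-1}.\]
These are fixed by $T_e$, and they satisfy $X_e=\theta_eX_{\overline e}$ and
$F_e\theta_e=F_{\overline e}$. By (b), the second term of $X_e$ lies in
$W_{o(e)}$ and the second term of $F_e$ vanishes on $U_{o(e)}$. Thus if
$o(e)=o(e')=s$ and $g\in G_s$ then
\[F_e(gX_{e'})=c_ea_{e'}\,f_e(gx_{e'})
+c_{\overline e}\,a_{\overline{e'}}\,\kappa\]
for some $\kappa\in k$. The two monomials are different, so by (a) this is non
zero unless $e=e'$ and $g\in T_e$. Also $F_e(X_e)=0$, because
$f_e(x_e)=f_{\overline e}(x_{\overline e})=0$. Hence the rank one operator
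$X_eF_e$ has square zero, and it commutes with $T_e$.

Choose signs with $\epsilon_{\overline e}=-\epsilon_e$ and represent the edge
$e$ by
\[(I+\epsilon_eu\,X_eF_e)\,\theta_e=\theta_e+\epsilon_eu\,X_eF_{\overline e}.\]
This has determinant one and satisfies both types of relation. So we have a
representation of the fundamental group in $SL(d,\C)$, which is faithful on the
base vertex group. A reduced word (\ref{word}) with $m\geq 1$ is sent to a
polynomial in $u$, in which the coefficient of $u^m$ is
\[\pm\Big(\prod_{i=1}^{m-1}F_{\overline e_i}(g_iX_{e_{i+1}})\Big)\,
(g_0X_{e_1})(F_{\overline e_m}g_m).\]
This is a non zero multiple of a rank one operator, so the word is not sent to
the identity.
\end{proof}

For free products we quote the theorem of Nisnevi\v{c} \cite{nis}. If $A$ and
$B$ are finitely generated subgroups of $GL(d,\C)$ containing no scalar matrix
other than the identity, then $A*B$ embeds in $GL(d,\C)$.

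\section{Hyperbolic pieces}

A {\it hyperbolic piece} is a compact connected oriented 3-manifold $N$, with
non empty boundary consisting of tori, whose interior has a complete hyperbolic
metric of finite volume. The boundary tori are given the boundary orientation.
We take the holonomy $\pi_1N\rightarrow PSL(2,\C)$ coming from an orientation
preserving developing map. After conjugation, a boundary torus $T$ acts by
translations $\zeta\mapsto\zeta+\psi(t)$, and we call the kernel $z_T$ of
$\psi:T_\C\rightarrow\C$ the {\it cusp direction}. It is non real because
$\psi(T)$ is a lattice. Its sign records whether $\psi$ preserves orientation,
so it is the same for every cusp of every hyperbolic piece.

The holonomy lifts to $SL(2,\C)$ by \cite{cul}. The entries of the lift,
together with $1/2$, generate a finitely generated ring. On reducing modulo a
maximal ideal we obtain a finite index subgroup with no element of trace $-2$.
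In the corresponding cover, each boundary torus $T$ acts on $\C^2$ by
$J_{z_T}$.

Let $x_T\in\C^2$ span the line fixed by $T$ and put
$f_T=\det(x_T,\,\cdot\,)$. The boundary tori correspond to the orbits of
parabolic fixed points, and $T$ is the whole stabiliser of its fixed point.
Hence for boundary tori $T,T'$ and $g\in\pi_1N$ we have
\begin{equation}\label{cusp}
f_T(gx_{T'})=0\quad\mbox{if and only if}\quad T=T'\mbox{ and }g\in T.
\end{equation}
This will give us Condition (a) of Proposition \ref{glue}.

We will also use the standard fact that the kernel $K$ of
\[H_1(\partial N;\C)=\bigoplus_TT_\C\longrightarrow H_1(N;\C)\]
is isotropic for the intersection form. Note that $K$ is invariant under
complex conjugation.

\subsection{Prescribing the boundary}

A {\it marking} of $N$ is a choice of some boundary tori (possibly none or all
of them), together with a slope on each. In our application the marked tori are
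the ones next to a Seifert fibred piece, and the slope is the fibre of that
piece. A finite cover of $N$ inherits a marking. Let $E(N)$ be the quotient of
$H_1(N;\C)$ by the span of the marked slopes. We write $[x]$ for the class of
$x$ in $E(N)$, and $E_T$ for the image of $T_\C$. Complex conjugation acts on
$E(N)$ and preserves each $E_T$. We say that $N$ is {\it ample} if:\\
(1) $T_\C$ injects into $H_1(N;\C)$ for every boundary torus $T$;\\
(2) $E_T$ has dimension 1 if $T$ is marked, and dimension 2 if not;\\
(3) $E_S\neq E_T$ for distinct unmarked tori $S$ and $T$.

\begin{thm}\label{aux}
Let $N$ be an ample marked hyperbolic piece, with a direction $v_T$ on each
boundary torus $T$. Suppose that $v_T$ is the marked slope when $T$ is marked,
and that the remaining $v_T$ are non real and all have the same sign. Then
$\pi_1N$ has a 5-dimensional unipotent representation whose restriction to
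every boundary torus $T$ is isomorphic to $J_{v_T}\oplus Q$.
\end{thm}
\begin{proof}
Put $H=H_1(N;\C)$, and use (1) to regard each $T_\C$ as a subspace of $H$. We
begin with two observations.

First, {\it the classes $[v_S]$ for unmarked $S$ are linearly independent}. A
relation between them with coefficients $c_S$ gives an element
$x=\sum c_Sv_S$ of $K$, where the sum is now over all boundary tori. As
$\overline x$ also lies in $K$, we have
\[0=x\cdot\overline x=\sum_S|c_S|^2\,(v_S\cdot\overline{v_S}).\]
The marked tori contribute zero. For the unmarked tori, the numbers
$i\,(v_S\cdot\overline{v_S})$ are non zero and of one sign. Thus $c_S=0$ for
all unmarked $S$.

Second, {\it if $S$ is unmarked and $T\neq S$ then $[v_S]\notin E_T$}.
Otherwise $E_T$ would also contain $[\overline{v_S}]$, and so all of $E_S$.
This contradicts (2) if $T$ is marked and (3) if it is not.

Now choose a non zero vector $\xi_S\in\C^2$ for each boundary torus $S$. We
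take the same vector $\xi_0$ for all marked tori, and pairwise non proportional
vectors for the unmarked tori. Let $\Lambda\subseteq\C^2\otimes H$ be the span
of all the tensors $\xi_S\otimes v_S$. We claim that
\begin{equation}\label{key}
\Lambda\cap(\C^2\otimes T_\C)=\C\,(\xi_T\otimes v_T)
\quad\mbox{for every boundary torus }T.
\end{equation}
To see this, extend $v_T$ to a basis $v_T,w$ of $T_\C$. By (2), the class $[w]$
is not a multiple of $[v_T]$. Suppose that
\begin{equation}\label{rel}
\eta\otimes w+\eta'\otimes v_T=\sum_Sc_S\,\xi_S\otimes v_S,
\end{equation}
and let $\mathcal S$ be the set of unmarked tori $S\neq T$ with $c_S\neq0$.
Projecting to $\C^2\otimes E(N)$ kills the marked terms and leaves
\begin{equation}\label{rel2}
\eta\otimes[w]+(\eta'-c_T\xi_T)\otimes[v_T]
=\sum_{S\in\mathcal S}c_S\,\xi_S\otimes[v_S].
\end{equation}
Take a non zero functional $\lambda$ on $\C^2$ with $\lambda(\eta)=0$ and apply
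it to the first factor. Either $[v_T]$ is zero or $T$ is unmarked, so the first
observation gives $\lambda(\xi_S)=0$ for all $S\in\mathcal S$. These vectors
$\xi_S$ are pairwise non proportional, so $\mathcal S$ has at most one element.
If it had one, then (\ref{rel2}) would put $[v_S]$ in $E_T$, against the second
observation. Hence $\mathcal S$ is empty, and (\ref{rel2}) now forces $\eta=0$.

If $T$ is unmarked then $[v_T]\neq0$, so (\ref{rel2}) also gives
$\eta'=c_T\xi_T$. If $T$ is marked then only marked tori contribute to the
right hand side of (\ref{rel}). Thus $\eta'\otimes v_T$ lies in
$\xi_0\otimes H$, and as $v_T\neq0$ in $H$ we see that $\eta'$ is a multiple of
$\xi_0=\xi_T$. This proves (\ref{key}).

Let $Y$ be the dual of $\C^2$. The dual of $\C^2\otimes H$ is
$\mbox{Hom}(\pi_1N,Y)$, and we let $\Lambda^\perp$ be the annihilator of
$\Lambda$ in this space. By (\ref{key}), restriction to $T$ maps
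$\Lambda^\perp$ {\it onto} the 3-dimensional space
\[Z_T=\{\Phi\in\mbox{Hom}(T,Y):\langle\Phi(v_T),\xi_T\rangle=0\}.\]
So the triples in $\Lambda^\perp$ which restrict to a basis of $Z_T$ form a non
empty Zariski open set. There are only finitely many tori, so we can choose
$\Phi_1,\Phi_2,\Phi_3\in\Lambda^\perp$ which do this for every $T$. We let
$g\in\pi_1N$ act on $Y\oplus\C^3$ by
\[g\,(y;s_1,s_2,s_3)
=\big(y+s_1\Phi_1(g)+s_2\Phi_2(g)+s_3\Phi_3(g)\,;\,s_1,s_2,s_3\big).\]

It remains to identify the restriction to a torus $T$. Take a basis $y_1,y_2$
of $Y$ with $\langle y_1,\xi_T\rangle=1$ and $\langle y_2,\xi_T\rangle=0$. With
$\psi,\alpha,\beta$ as in the definitions of $J_{v_T}$ and $Q$, the space $Z_T$
has basis $\psi y_1,\alpha y_2,\beta y_2$. Thus after a change of basis in
$\C^3$, the element $t\in T$ acts by
\[\sma{cc|ccc}1&0&\psi(t)&0&0\\0&1&0&\alpha(t)&\beta(t)\\ \hline
0&0&1&0&0\\0&0&0&1&0\\0&0&0&0&1\fma,\]
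which is $J_{v_T}\oplus Q$.
\end{proof}

\subsection{Finite covers}

We now show that ampleness can always be arranged in a finite cover, for which
we quote two results. By \cite{ag13} and \cite{wbook}, every lattice $\Gamma$
in $PSL(2,\C)$ is virtually special, and hence is virtually RFRS by
\cite{ag08}. All we need from this is that each infinite order element of
$\Gamma$ has a power which lies in a finite index subgroup $\Delta$ and is non
zero in $H_1(\Delta;\Q)$.

The other result is Thurston's hyperbolic Dehn surgery theorem (\cite{thu}
Chapter 5) in its orbifold form. If $N$ is a marked hyperbolic piece and $n$ is
large, then the quotient of $\pi_1N$ by the $n$th powers of the marked slopes
is a lattice in $PSL(2,\C)$. The unmarked tori inject into this quotient and
the marked tori have infinite image.

\begin{lem}\label{ab}
Let $B_1,\ldots,B_r$ be finitely generated abelian subgroups of a lattice
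$\Gamma$ in $PSL(2,\C)$. Then there is a finite index normal subgroup
$\Gamma_0$ of $\Gamma$ such that, for every conjugate $B$ of any $B_j$, the map
$B\cap\Gamma_0\rightarrow H_1(\Gamma_0;\Q)$ has finite kernel.
\end{lem}
\begin{proof}
For $\Delta$ of finite index in $\Gamma$, let $K_j(\Delta)$ be the kernel of
$B_j\cap\Delta\rightarrow H_1(\Delta;\Q)$. This can only shrink when $\Delta$
does. If $K_j(\Delta)$ contains an element $g$ of infinite order, then some
power of $g$ is non zero in $H_1(\Delta';\Q)$ for a finite index subgroup
$\Delta'$ of $\Delta$. Then $K_j(\Delta')$ meets $\langle g\rangle$ trivially,
so it has smaller rank than $K_j(\Delta)$. After finitely many steps every
$K_j$ is finite, and we let $\Gamma_0$ be the normal core of the subgroup we
have reached. Normality takes care of the conjugates.
\end{proof}

\begin{prop}\label{ample}
Every marked hyperbolic piece has an ample finite cover. Moreover every finite
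cover of an ample piece is ample.
\end{prop}
\begin{proof}
A finite cover $N'\rightarrow N$ induces maps $H_1(N';\C)\rightarrow H_1(N;\C)$
and $E(N')\rightarrow E(N)$. If the torus $T'$ lies over $T$ then the second
map sends $E_{T'}$ onto $E_T$. Therefore (1) and (2) pass to finite covers.
Also if $E_S\neq E_T$, then $E_{S'}\neq E_{T'}$ for all tori $S'$ over $S$ and
$T'$ over $T$.

Next suppose that $N$ satisfies (2), and that $T'$ and $T''$ are distinct tori
of $N'$ over the {\it same} unmarked torus $T$. We claim that
$E_{T'}\neq E_{T''}$. If not, there is an isomorphism
$\iota:T'_\C\rightarrow T''_\C$ with $[\iota x]=[x]$ for all $x$. Thus
$x-\iota x+r(x)$ lies in the kernel $K$ for $N'$, where $r(x)$ is some
combination of marked slopes. As $K$ is isotropic and the marked slopes do not
intersect each other, we obtain
\[x\cdot y+\iota x\cdot\iota y=0\quad\mbox{for all }x,y\in T'_\C.\]
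On the other hand $T_\C$ injects into $E(N)$, so $x$ and $\iota x$ have the
same image in $T_\C$. Both covering maps to $T$ preserve the boundary
orientation, so $\iota$ multiplies the intersection form by a positive number.
This contradiction proves the claim. Together with the previous paragraph, it
shows that finite covers of ample pieces are ample.

We now find a cover satisfying (1) and (2). For (1) we apply Lemma \ref{ab} to
the boundary tori in $\pi_1N$. For (2) we apply it to their images in the
lattice $\Gamma$ given by Dehn surgery, and we let $N'$ be the cover
corresponding to the preimage of $\Gamma_0$. The marked slopes of $N'$ have
finite order in $\Gamma_0$, so $H_1(N';\C)\rightarrow H_1(\Gamma_0;\C)$ factors
through $E(N')$. In $H_1(\Gamma_0;\C)$ the unmarked tori have 2-dimensional
image and the marked tori have non zero image, so (2) holds for $N'$. A common
finite cover $N_0$ then satisfies both conditions.

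Finally let $S$ and $T$ be distinct unmarked tori of $N_0$. Temporarily mark
$T$ as well, with any slope, and take a finite cover $N_{S,T}$ of $N_0$ which
satisfies (2) for this larger marking. Returning to the original marking, we
have found a quotient of $E(N_{S,T})$ in which the tori over $S$ have
2-dimensional image and the tori over $T$ have 1-dimensional image. Hence
$E_{S'}\neq E_{T'}$ for all $S'$ over $S$ and $T'$ over $T$. Now take a common
finite cover of $N_0$ and all the $N_{S,T}$. It satisfies (3) for pairs of tori
over different tori of $N_0$ by construction, and for pairs over the same torus
by the claim above.
\end{proof}

\section{Seifert fibred pieces}

We only need products $F\times S^1$, where $F$ is a compact orientable surface
with non empty boundary and negative Euler characteristic. We call these
{\it product pieces} and write $h$ for the fibre. Give the interior of $F$ a
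complete hyperbolic metric of finite area, lift the holonomy of the free group
$\pi_1F$ to $SL(2,\R)$, and send $h$ to the identity. We refer to this
representation on $\C^2$ as the holonomy of the piece. Its kernel is
$\langle h\rangle$.

As before, we can replace $F$ by a finite cover in which no element has trace
$-2$, and we can also assume that this cover has genus at least two. Then each
boundary torus acts by $J_h$. Moreover (\ref{cusp}) holds for this piece and
for all of its finite covers, for the same reason as in Section 3.

\begin{prop}\label{seif}
Suppose that $F$ has genus at least two, and that on each boundary torus $T$ of
$F\times S^1$ we are given a direction $v_T$ other than that of $h$. Then
$\pi_1F\times\langle h\rangle$ has a representation in $SL(5,\C)$ whose
restriction to every $T$ is isomorphic to $J_{v_T}\oplus Q$.
\end{prop}
\begin{proof}
We have
\[\pi_1F=\langle a_1,b_1,\ldots,a_g,b_g,c_1,\ldots,c_k\,|\,
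[a_1,b_1]\ldots[a_g,b_g]=c_1\ldots c_k\rangle,\]
where $[a,b]=aba^{-1}b^{-1}$. The $j$th boundary torus is
$\langle h,c_j\rangle$, and its given direction can be written as
$c_j-\lambda_jh$ for some $\lambda_j\in\C$. Put
$\lambda=\lambda_1+\ldots+\lambda_k$. Let $E_{ij}$ be the usual 5 by 5 matrix
units and set
\[h\mapsto I+E_{13}+E_{24},\qquad c_j\mapsto I+\lambda_jE_{13}+E_{25}.\]
On coordinates 1 and 3 the $j$th torus acts by $J_{c_j-\lambda_jh}$, and on
coordinates 2, 4 and 5 it acts by $Q$. The product of the $c_j$ is sent to
$(I+\lambda E_{13})(I+kE_{25})$.

Let $D$ be a scalar multiple of $\mbox{diag}(1,1,1,1,1/2)$ with determinant
one, and set
\[a_1\mapsto I+\lambda E_{15},\quad b_1\mapsto I+E_{53},\quad a_2\mapsto D,
\quad b_2\mapsto I+kE_{25}.\]
The remaining generators are sent to $I$. Then $[a_1,b_1]$ is sent to
$I+\lambda E_{13}$ and $[a_2,b_2]$ is sent to $I+kE_{25}$, so the relation
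holds. Finally $E_{13},E_{15},E_{25},E_{53}$ and $D$ all commute with
$E_{13}+E_{24}$, so the image of $h$ is central.
\end{proof}

As $h$ has infinite order in this representation, its direct sum with the
holonomy is faithful.

\section{Dimension seven in a finite cover}

By geometrisation (see \cite{afw}), a closed orientable aspherical 3-manifold
has a finite cover of one of the following types:\\
(i) a hyperbolic manifold;\\
(ii) a torus bundle over the circle;\\
(iii) an orientable circle bundle over a closed orientable surface of genus at
least two;\\
(iv) a manifold with non trivial JSJ decomposition into hyperbolic pieces and
product pieces, where the two fibres differ on any torus that has a product
piece on both sides.

We will also use Theorem A of Wilton and Zalesskii \cite{wz}. This implies that
the fundamental group of a closed orientable irreducible 3-manifold induces the
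full profinite topology on each of its JSJ vertex groups. Thus, given a finite
cover $N'$ of each piece $N$, there is a finite regular cover of the whole
manifold in which every piece over $N$ is a cover of $N'$.

\begin{thm}\label{closed}
The fundamental group of a closed orientable aspherical 3-manifold $M$ has a
finite index subgroup which embeds in $SL(7,\C)$.
\end{thm}
\begin{proof}
We can assume that $M$ is of one of the four types above. In case (i) we lift
the holonomy to $SL(2,\C)$. In case (ii) the group $\Z^2\rtimes\Z$ embeds in
$SL(3,\C)\times SL(2,\C)$, by its affine action on the plane together with a
faithful representation of the quotient $\Z$. In case (iii) the fibre $h$ is
central and the remaining relation is $[a_1,b_1]\ldots[a_g,b_g]=h^n$. We take a
faithful representation of the base surface group in $SL(2,\R)$, and add the
3-dimensional representation sending $a_1,b_1,h$ to
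$I+nE_{12},I+E_{23},I+E_{13}$ and the other generators to $I$. The sum is
faithful. So five dimensions suffice in these three cases.

In case (iv) we orient each piece as a submanifold of $M$. For a boundary torus
$T$ of a piece $N$, let $z_T$ be the cusp direction if $N$ is hyperbolic and
the fibre if $N$ is a product. Let $z'_T$ be the direction on $T$ obtained in
the same way from the piece on the other side. These directions lift to all
finite covers.

Suppose that $N$ is hyperbolic. We mark each torus that has a product piece on
its other side, using the slope $z'_T$. On every unmarked torus, $z'_T$ is a
cusp direction for the opposite orientation, so these directions are non real
and all have the same sign. By Proposition \ref{ample} we can take a finite
cover $N'$ which is ample, and in which the lifted holonomy has no element of
trace $-2$. Let $U$ be this holonomy, and let $W$ be the representation of
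$\pi_1N'$ given by Theorem \ref{aux} with $v_T=z'_T$.

Suppose instead that $N$ is a product. Then $z'_T$ is either non real or a
slope other than the fibre. We take a finite cover $N'$ as in Section 4, with
holonomy $U$, and let $W$ be given by Proposition \ref{seif} with $v_T=z'_T$.

In both cases $U\oplus W$ is a faithful representation of $\pi_1N'$ in
$SL(7,\C)$, and on every boundary torus $T$ of $N'$ we have
\begin{equation}\label{match}
U|_T\cong J_{z_T}\qquad\mbox{and}\qquad W|_T\cong J_{z'_T}\oplus Q.
\end{equation}
All of this remains true when we restrict to a further finite cover of $N'$. So
by \cite{wz} there is a finite cover $M'$ of $M$ in which every piece has such
a representation.

We apply Proposition \ref{glue} to the decomposition of $M'$ along these tori.
Condition (a) is (\ref{cusp}). Passing from one side of a torus $T$ to the
other exchanges $z_T$ and $z'_T$. Thus by (\ref{match}) both sides restrict to
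\[J_{z_T}\oplus J_{z'_T}\oplus Q,\]
with $U$ being the first summand on one side and the second summand on the
other. Identifying the corresponding summands gives an isomorphism as in
Condition (b). Therefore $\pi_1M'$ embeds in $SL(7,\C)$.
\end{proof}

\begin{thm}\label{main}
If $G$ is a finitely generated group which is the fundamental group of a
3-manifold, then $G$ has a finite index subgroup which embeds in $GL(7,\C)$,
and hence in $GL(14,\R)$.
\end{thm}
\begin{proof}
By \cite{sco} we can assume that the manifold is compact, and on taking a
double cover that it is orientable. The sphere and loop theorems then express
$G$ as a free product $G_1*\ldots*G_r$. Each $G_j$ is finite, or infinite
cyclic, or the infinite fundamental group of a compact orientable irreducible
manifold whose boundary is incompressible or empty. If the boundary is non
empty then the double of this manifold is closed and aspherical, and $G_j$ is a
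retract of its fundamental group. So by Theorem \ref{closed}, each $G_j$ has a
torsion free normal subgroup $H_j$ of finite index which embeds in $SL(7,\C)$.
Being torsion free, the image of $H_j$ contains no non trivial scalar.

The kernel of $G\rightarrow\prod_jG_j/H_j$ has finite index in $G$. By the
Kurosh subgroup theorem it is a free product of finitely many groups, each
infinite cyclic or isomorphic to some $H_j$. We now apply Nisnevi\v{c}'s
theorem repeatedly. No scalars appear along the way, because a non trivial free
product has trivial centre.
\end{proof}

\section{Bounds without a finite cover}

In this section we consider connected oriented manifolds $M$ obtained from
finitely many hyperbolic pieces by gluing some or all of the boundary tori in
pairs. No torus is marked. Thus a piece $N$ is ample exactly when its boundary
tori inject into $H_1(N;\Q)$ with pairwise distinct images.

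If the pieces are already ample then the only reason for a finite cover in
Theorem \ref{closed} was to remove the trace $-2$. We can avoid this by using
the symmetric square of the holonomy instead.

\begin{thm}\label{nocover}
If $M$ is glued from ample hyperbolic pieces then $\pi_1M$ embeds in
$SL(33,\C)$.
\end{thm}
\begin{proof}
Let $N$ be a piece. For each boundary torus $T$, let $z=z_T$ be the cusp
direction and let $z'=z'_T$ be the cusp direction from the other side. If $T$
is not glued to anything then we put $z'=\overline z$. The directions $z_T$ all
have one sign and the directions $z'_T$ all have the other. Theorem \ref{aux}
therefore gives two 5-dimensional representations $A$ and $A'$ of $\pi_1N$ such
that, for every $T$,
\[A|_T\cong J_z\oplus Q\qquad\mbox{and}\qquad A'|_T\cong J_{z'}\oplus Q.\]
Since every $T_\C$ injects into $H_1(N;\C)$, a generic pair of homomorphisms
$\alpha,\beta:\pi_1N\rightarrow\C$ is linearly independent on every $T$. This
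gives a 3-dimensional unipotent representation $B$ with $B|_T\cong Q$ for all
$T$.

Let $U$ be the symmetric square of the lifted holonomy. This is faithful and
restricts to $\Sym^2J_z$ on $T$, whatever the signs of the traces. We put
$W=(A\otimes B)\oplus\Sym^2A'$, so that $U\oplus W$ has determinant one and
dimension $3+15+15=33$. Its restriction to $T$ is
\[\Sym^2J_z\oplus\Sym^2J_{z'}\oplus(J_z\otimes Q)\oplus(J_{z'}\otimes Q)
\oplus(Q\otimes Q)\oplus\Sym^2Q,\]
where $U$ is the first summand and $W$ is the sum of the others. This
expression is symmetric in $z$ and $z'$, so Condition (b) of Proposition
\ref{glue} holds. Condition (a) follows from (\ref{cusp}) on taking the squares
of $x_T$ and $f_T$.
\end{proof}

\begin{co}
Suppose that $M$ is glued from the exteriors of hyperbolic links in $S^3$, each
with at least three components and with all pairwise linking numbers non zero.
Then $m_0(\pi_1M)\leq33$.
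\end{co}
\begin{proof}
The meridians $\mu_i$ form a basis for the homology of such an exterior. The
image of the $i$th torus is spanned by $\mu_i$ and
$\sum_{j\neq i}\mbox{lk}(i,j)\mu_j$. This is a plane, and it contains no other
meridian, so the exterior is ample.
\end{proof}

For arbitrary pieces we need one more known fact, which is a consequence of the
special quotient theorem in \cite{wbook} (see also \cite{pw}). For each
hyperbolic piece $N$ there is $k>0$ such that, for every positive multiple $n$
of $k$, some finite index normal subgroup of $\pi_1N$ meets every boundary
torus $T$ in exactly $nT$.

\begin{co}\label{finite}
For every finite set $\mathcal N$ of hyperbolic pieces there is a number $d$
such that $m_0(\pi_1M)\leq d$ for all $M$ glued from copies of members of
$\mathcal N$.
\end{co}
\begin{proof}
By Proposition \ref{ample}, each $N\in\mathcal N$ has an ample finite regular
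cover. Let $n$ be a common multiple of the degrees of these covers and of the
numbers $k$ above. On intersecting the two normal subgroups for each $N$, we
obtain an ample finite regular cover $N'$ in which every boundary torus is the
cover of some $T$ corresponding to $nT$. Let $D$ be a common multiple of the
degrees $d_N$ of the covers $N'\rightarrow N$.

Given $M$, we take $D/d_N$ copies of $N'$ for each copy of $N$ in $M$. Over
each glued torus there are then $D/n^2$ boundary tori on either side. The
gluing map lifts to these because $nT$ is characteristic in $T$. Matching them
up gives a possibly disconnected cover of $M$ of degree $D$. Theorem
\ref{nocover} applies to any component of this cover, so $m_0(\pi_1M)\leq33D$.
\end{proof}

A piece with only one boundary torus is never ample, because half of the
homology of the boundary dies in the piece. This is where our method needs a
finite cover, and it suggests the first of two closing questions.\\
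{\bf Question 1}: Is $m_0(\pi_1M)$ bounded as $M$ ranges over the closed
manifolds glued from two hyperbolic knot exteriors?\\
{\bf Question 2}: What is the least $d$ such that every finitely generated
3-manifold group has a finite index subgroup which embeds in $GL(d,\C)$?

\end{document}
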